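# Absolute continuity for nonlinear recursions with discrete innovations, with an application to Elo ratings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Recursions $X_t=X_{t-1}+\gamma F_{\varepsilon_t}(X_{t-1})$ in $\mathbb R^d$ are considered whose innovations take finitely many values. Under a stability condition and a Lie bracket condition it is proved that the stationary distribution has a density for every sufficiently small step size $\gamma$. No parameter has to be generic or algebraic. The result is applied to the Elo rating system with any number of players and win/loss or win/draw/loss scores. For small $K$-factors this answers a question of Cortez and Tossounian.

## 1 Introduction

A basic question about a random recursion is whether its stationary distribution has a density. When the innovations take finitely many values, all transition laws are atomic and the usual tools do not apply. The classical example is the AR(1) process with innovations $\pm1$, whose stationary law is a Bernoulli convolution. It is singular for certain algebraic coefficients in $(1/2,1)$ (Erdős (1939)) and absolutely continuous for almost all coefficients in this interval (Solomyak (1995)). Results for individual affine or projective systems use arithmetic information (cf. Varjú (2019), Kittle (2023), Kittle and Kogler (2024), arXiv:2612.39357).

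For nonlinear contractions the transversality method gives densities for almost every parameter in suitable conformal families (cf. Simon, Solomyak and Urbański (2001), arXiv:2612.33104). Brown, Lee, Obata and Ruan (2024, 2025) obtain densities for random surface diffeomorphisms with expanding directions. The recursions used in statistics are usually of a different kind. They are contracting, multivariate and not conformal, and their parameters are given. An example is stochastic gradient descent with constant step size on finitely many data points (cf. Dieuleveut, Durmus and Bach (2020), Shirokoff and Zaleski (2024)).

Another example is the Elo rating system, studied as a Markov chain by Aldous (2017) and Olesker-Taylor and Zanetti (2024). Cortez and Tossounian (2024) prove exponential convergence to a unique stationary distribution with full support. Their simulations suggest that it has a density even for binary scores, and they leave this open in their concluding section.

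We prove that the density exists for any number of players, any true skills and every sufficiently small $K$-factor. This follows from a general criterion, stated in Section 2. In Section 3 we construct a coupling which shows that a long composition of the random maps behaves as if it were preceded by a random polynomial of high degree. In Section 4 we deduce that the high frequencies of the stationary distribution decay in $L^1$. In Section 5 the criterion is verified for Elo ratings. Section 6 contains concluding remarks. The proofs of the auxiliary estimates are collected in Supplement A.

Several ingredients are known from other settings. The words in Lemma 3.1 are modelled on the semigroup laws for nilpotent groups of Mal'cev and of Neumann and Taylor (1963). Adjusting the noise to keep two solutions close is the idea of asymptotic coupling (cf. Hairer (2002)). Lemma 4.2 is a continuous version of sampling with $k$-wise independent points (cf. Bellare and Rompel (1994)), combined with a restriction to separated pieces as in Bourgain and Guth (2011). Littlewood–Paley pieces in $L^1$ are also used by Algom, Rodriguez Hertz and Wang (2026).

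## 2 A general result for nonlinear recursions

Let $\mathcal A$ be a finite set and let $\varepsilon_t$ be i.i.d. with $\mathbb P(\varepsilon_t=a)=p_a>0$, $a\in\mathcal A$. For vector fields $F_a:\mathbb R^d\to\mathbb R^d$ consider
$$X_t=f_{\varepsilon_t}(X_{t-1}),\qquad f_a(x):=x+\gamma F_a(x).\tag{1}$$
Put $\bar F:=\sum_ap_aF_a$. For a word $w=a_1\dots a_l$ write $f_w:=f_{a_l}\circ\dots\circ f_{a_1}$ and $p(w):=p_{a_1}\cdots p_{a_l}$.

Let $[Y,Y']:=DY'\cdot Y-DY\cdot Y'$. Define $V_1:=\operatorname{span}\{F_a\}$ and $V_{\nu+1}:=\operatorname{span}[V_1,V_\nu]$. By the Jacobi identity, $[V_\nu,V_\mu]\subset V_{\nu+\mu}$.

Let $J_m$ be the space of polynomial maps $\mathbb R^d\to\mathbb R^d$ of degree at most $m$, normed by the largest absolute value of a coefficient. The $m$-jet $j_yY\in J_m$ is the Taylor polynomial at $0$ of $z\mapsto Y(y+z)$.

**Assumption 2.1.**

- **(A1)** The $F_a$ are smooth, and they and all their derivatives are bounded.
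- **(A2)** There is $\kappa>0$ with $\langle x,\bar F(x)\rangle\le-\kappa\min\{|x|,|x|^2\}$ for all $x$.
- **(A3)** For every $m$ there is $\nu\ge2$ such that the $m$-jets $j_0Y$, $Y\in V_\nu$, fill $J_m$.

(A2) makes $0$ a stable equilibrium of the mean dynamics. (A3) resembles Hörmander's condition, but it concerns jets instead of values. It fails for affine recursions.

**Theorem 2.2 (Absolute continuity).** *Suppose that Assumption 2.1 holds. Then there are $\gamma_0,s>0$ such that for every $\gamma\in(0,\gamma_0]$, every stationary distribution $\pi$ of (1) has a Lebesgue density $\varrho$, and*
$$\int|\varrho(x+y)-\varrho(x)|\,dx\le C_\gamma|y|^s,\qquad y\in\mathbb R^d.$$

Until the end of Section 4, Assumption 2.1 is in force, $\gamma$ is small and $\pi$ is stationary. Constants $c,C,C_j$ do not depend on $\gamma$, while $C_\gamma$ may.

**Behaviour near the equilibrium:** The next three statements are proved in Supplement A. Put $h(x):=\min\{|x|^2,1\}$.

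**Lemma 2.3.** *There are $\theta,R>0$ such that, for small $\gamma$, the function $U(x):=\exp(\theta\sqrt{1+|x|^2}/\gamma)$ satisfies $\int U\,d\pi\le C_\gamma$ and*
$$\mathbb P_x\Big(\sum_{t=0}^{T-1}h(X_t)\ge R^2\gamma T\Big)\le U(x)e^{-\gamma T}\qquad\text{for all }x,\ T.$$

**Lemma 2.4.** *There are $\tau\ge1$, $\Lambda\ge e$ and $r_0\in(0,1)$ such that the following holds for small $\gamma$. Let $n:=\lceil\tau/\gamma\rceil$, and let $W$ be a word of length $n$ with law $p$.*

1. *For every word $w$ of length $l\le n$, $f_w$ is a diffeomorphism, $f_w$ and $f_w^{-1}$ are $\Lambda$-Lipschitz, and $\|f_w^{\pm1}-\mathrm{id}\|_{C^j}\le C_jl\gamma$ for all $j$.*
2. *Call $w$ contracting if $\|Df_w\|\le e^{-2}$ on $B(0,r_0)$. Then $\mathbb P(W\text{ is contracting})\to1$ as $\gamma\to0$.*
3. $\sup_y\mathbb P(|f_W^{-1}(y)|\le3R\sqrt\gamma)\le1/16$.

Words of length $n$ will be called *blocks*.

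**Proposition 2.5 (Small balls).** *With $\alpha:=\log2/\log\Lambda\in(0,1)$, we have $\pi(B(y,r))\le C_\gamma r^\alpha$ for all $y$ and $r>0$.*

It is important below that $\alpha$ does not depend on $\gamma$.

## 3 A coupling for the jets of the recursion

In this section $m\ge1$ is fixed, $\nu$ is taken from (A3), and constants may depend on $m$. We show that a small perturbation of the initial $m$-jet can be compensated, for arbitrarily long times, by rearranging a few innovations in each block.

### 3.1 Rearrangements and brackets

Call a vector field $Y$ *attainable at order $\mu$* if there are words $w^+,w^-$, each a rearrangement of the other, such that
$$f_{w^+}-f_{w^-}=\gamma^\mu Y+O(\gamma^{\mu+1})\quad\text{in every }C^j\text{ norm, as }\gamma\to0.$$

**Lemma 3.1.** *For $\mu\ge2$, the span of the fields attainable at order $\mu$ contains $V_\mu$.*

*Proof.* For $\mu=2$ use $f_{aa'}-f_{a'a}=\gamma^2[F_a,F_{a'}]+O(\gamma^3)$.

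Let $Y$ be attained at order $\mu$, and put $\Delta:=f_{w^+}-f_{w^-}$. Let $w$ be any word, and let $S$ be the sum of the $F_a$ over the letters of $w^-w$. Both $f_{w^-w}$ and $f_{ww^-}$ equal $\mathrm{id}+\gamma S+O(\gamma^2)$. Hence
$$\begin{aligned}
f_{w^-ww^+}&=f_{w^-ww^-}+\Delta+\gamma\,D\Delta\cdot S+O(\gamma^{\mu+2}),\\
f_{w^+ww^-}&=f_{w^-ww^-}+\Delta+\gamma\,DS\cdot\Delta+O(\gamma^{\mu+2}).
\end{aligned}$$
So $[S,Y]$ is attainable at order $\mu+1$. The fields obtained from $w=a$ and from the empty word differ by $[F_a,Y]$. ∎

### 3.2 Compensation of perturbations

For $P\in J_m$ and a map $\phi$ that is smooth near $P(0)$, put $\phi\star P:=j_0(\phi\circ P)$. This depends only on the $m$-jet of $\phi$ at $P(0)$, and $(\phi\circ\phi')\star P=\phi\star(\phi'\star P)$.

For $y\in\mathbb R^d$ and $E\in J_m$ let
$$u_{y,E}(x):=x+E(x-y).$$
For words $w,\tilde w$ define
$$\Psi(y,E,w,\tilde w):=j_{y'}\big(f_w\circ u_{y,E}\circ f_{\tilde w}^{-1}-\mathrm{id}\big),\qquad y':=f_{\tilde w}(y).$$
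This describes how an error $E$ is propagated: if $Q(0)=y$, then
$$f_w\star(u_{y,E}\star Q)=u_{y',\Psi(y,E,w,\tilde w)}\star(f_{\tilde w}\star Q).\tag{2}$$
Concatenating words corresponds to iterating $(y,E)\mapsto(y',\Psi)$. Since $\Psi(y,0,w,w)=0$, Lemma 2.4(1) gives a constant $C_*\ge1$ with
$$\|\Psi(y,E,w,w)\|\le C_*\|E\|\qquad\text{for }\|E\|\le1\text{ and }w\text{ of length at most }n.\tag{3}$$

**Lemma 3.2 (One block).** *There are $r_1,M>0$ with the following property. Let $\delta:=M\gamma^\nu$, $|y|\le r_1$ and $\|E\|\le\delta$. For small $\gamma$ there is a measure $\lambda_{y,E}$ on pairs of blocks $(w,\tilde w)$ such that*

1. *both marginals are at most $p$;*
2. *the total mass tends to $1$ as $\gamma\to0$, uniformly in $y,E$;*
3. *$\|\Psi(y,E,w,\tilde w)\|\le\delta$ on the support.*

*Proof.* By (A3) and Lemma 3.1 there are fields $Y_l$, attained at order $\nu$ by words $w_l^\pm$, whose jets at $0$ form a basis of $J_m$. For $r_1$ small and $|y|\le r_1$, the $j_yY_l$ form a basis with uniformly bounded coordinate functionals. Rounding coordinates gives integers $k_l$ with $|k_l|\le C(M+1)$ and
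$$\Big\|E+\gamma^\nu\sum_lk_l\,j_yY_l\Big\|\le C'\gamma^\nu,\tag{4}$$
where $C'$ does not depend on $M$. Put $M:=2C_*C'$.

*Construction.* Among the first $n_1:=\lfloor\gamma^{-1/2}\rfloor$ positions of the block, reserve for each $l$ at least $c\gamma^{-1/2}$ intervals of the length of $w_l^\pm$. All these intervals are chosen disjoint. Draw $w$ from $p$, and call an interval of type $l$ *active* if it carries $w_l^+$ or $w_l^-$.

Condition on the set of active intervals and on all letters outside them. Since $p(w_l^+)=p(w_l^-)$, the signs of the active intervals are independent and fair. Let $B_l$ be the number of plus signs of type $l$, and let $\beta_l$ be its binomial probability function. Keep $w$ with probability
$$\prod_l\min\{1,\ \beta_l(B_l-k_l)/\beta_l(B_l)\}.$$
If it is kept, obtain $\tilde w$ by changing $k_l$ uniformly chosen plus signs of type $l$ to minus. For $k_l<0$, change $|k_l|$ minus signs to plus. Let $\lambda_{y,E}$ be the resulting subprobability law of $(w,\tilde w)$.

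*Marginals and mass.* The first marginal is at most $p$. The counts $(i_l)$ of $\tilde w$ receive conditional mass $\prod_l\min\{\beta_l(i_l),\beta_l(i_l+k_l)\}$, and by symmetry this mass is spread uniformly over the arrangements with these counts. So the second marginal is at most $p$ as well. The numbers of active intervals tend to infinity in probability, while the $k_l$ stay bounded. Therefore the total mass tends to $1$.

*The error.* Let $w',\tilde w'$ consist of the first $n_1$ letters of $w,\tilde w$. Every subword of these has a map of the form $\mathrm{id}+O(\sqrt\gamma)$ in all $C^j$ norms. Making the boundedly many changes one at a time gives
$$f_{w'}-f_{\tilde w'}=\gamma^\nu\sum_lk_lY_l+O(\gamma^{\nu+1/2}).$$
Thus, in $C^m$ near $x=y$,
$$f_{w'}(u_{y,E}(x))-f_{\tilde w'}(x)=E(x-y)+\gamma^\nu\sum_lk_lY_l(x)+O(\gamma^{\nu+1/2}).$$
Composing with $f_{\tilde w'}^{-1}$ and recentring changes the jet by $O(\gamma^{\nu+1/2})$. By (4), $\|\Psi(y,E,w',\tilde w')\|\le2C'\gamma^\nu=\delta/C_*$ for small $\gamma$. The remaining letters agree, so (3) proves the last assertion. ∎

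When this coupling fails, we repair the error by a correction from a finite list. Let $\mathcal E$ be a $\delta/2$-dense subset of $\{E\in J_m:\|E\|\le C_*\delta\}$. By scaling, its cardinality $n_0$ can be chosen independent of $\gamma$.

Given $x_0\in\mathbb R^d$, blocks $\tilde w_1,\dots,\tilde w_N$ and labels $c_1,\dots,c_N\in\mathcal E\cup\{\varnothing\}$, define $Q_0(z):=x_0+z$ and
$$Q_i':=f_{\tilde w_i}\star Q_{i-1},\qquad
Q_i:=\begin{cases}Q_i',&c_i=\varnothing,\\ u_{Q_i'(0),c_i}\star Q_i',&c_i\in\mathcal E.\end{cases}$$
Write $Q[\tilde w,c]:=Q_N$.

**Proposition 3.3 (Many blocks).** *Let $\epsilon>0$, and let $\gamma$ be small in terms of $m$ and $\epsilon$. For all $x_0$, $N$ and $E_0\in J_m$ with $E_0(0)=0$ and $\|E_0\|\le\delta$, there are random words $W=W_1\dots W_N$, $\tilde W=\tilde W_1\dots\tilde W_N$ and random labels $\mathbf c=(\mathbf c_1,\dots,\mathbf c_N)$ such that:*

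- *(a) The blocks $W_i$ are i.i.d. with law $p$.*
- *(b) $\mathbb P(\tilde W=\tilde w,\ \mathbf c=c)\le p(\tilde w)$ for all $\tilde w,c$.*
- *(c) With $Q:=Q[\tilde W,\mathbf c]$, we have $f_W\star(Q_0+E_0)=u_{Q(0),E_N}\star Q$ for some $E_N$ with $\|E_N\|\le\delta$.*
- *(d) Let $X_t$ be driven by $W$ from $X_0=x_0$. With probability at least $1-e^{-N}$, at most $\epsilon N$ indices $i$ satisfy both $\mathbf c_i\neq\varnothing$ and $|X_{(i-1)n}|\le r_1/2$.*

*The joint law can be chosen measurably in $E_0$.*

*Proof.* We maintain (c) block by block. Suppose it holds after $i-1$ blocks, with $y:=Q_{i-1}(0)$ and $E:=E_{i-1}$. Put $\lambda:=\lambda_{y,E}$ if $|y|\le r_1$, and $\lambda:=0$ otherwise. Let $\lambda^{(1)}$ be the first marginal of $\lambda$.

With probability $\lambda(w,\tilde w)$ set $(W_i,\tilde W_i,\mathbf c_i):=(w,\tilde w,\varnothing)$. Then (2) and Lemma 3.2 give (c) after $i$ blocks.

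With probability $p(w)-\lambda^{(1)}(w)$ set $W_i=\tilde W_i:=w$. By (3) we can choose $\mathbf c_i\in\mathcal E$ within $\delta/2$ of $E':=\Psi(y,E,w,w)$. The new error is the jet at $Q_i(0)$ of $u_{y',E'}\circ u_{y',\mathbf c_i}^{-1}-\mathrm{id}$, where the inverse is local. It equals $E'-\mathbf c_i+O(\delta^2)$ and so has norm at most $\delta$.

Given the past, $W_i$ has law $p$, and each value $(\tilde w_i,c_i)$ has probability at most $p(\tilde w_i)$. This proves (a) and (b).

By (c), $|X_{(i-1)n}-y|\le\sqrt d\,\delta\le r_1/2$. So the event counted in (d) has conditional probability at most $\eta$ at each step, where $\eta\to0$ as $\gamma\to0$. The probability that it occurs more than $\epsilon N$ times is at most $2^N\eta^{\epsilon N}\le e^{-N}$. All choices above are roundings or selections from finite sets, and can be made measurably. ∎

## 4 Decay of high frequencies

Let $\chi$ be a real even Schwartz function with $\hat\chi=1$ on $B(0,1)$ and $\hat\chi=0$ outside $B(0,2)$. Define $\hat\psi(\zeta):=\hat\chi(\zeta)-\hat\chi(2\zeta)$ and $\psi_\xi(x):=\xi^d\psi(\xi x)$. We will prove
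$$\|\pi*\psi_\xi\|_{L^1}\le C_\gamma\xi^{-s},\qquad\xi\ge1.\tag{5}$$
By duality it suffices to bound $\int g\,d\pi$ for $g=\phi*\psi_\xi$ with real $\phi$, $|\phi|\le1$. Since $\hat\psi$ vanishes near $0$, such a function satisfies, for every $k$,
$$|g|\le C,\qquad|\nabla g|\le C\xi,\qquad g=\Delta^kg_k\ \text{ with }g_k\text{ smooth and }|g_k|\le C_k\xi^{-2k},\tag{6}$$
where $\Delta$ is the Laplacian.

**Choice of constants:** We fix, in this order,
$$\sigma:=4+2\log\Lambda,\qquad r:=\lceil\sigma+2\rceil,\qquad A:=1+(\sigma+3)\dim J_r,$$
$$k:=\Big\lceil\frac{2(A+1)}\alpha\Big\rceil,\qquad q:=\Big\lceil\frac{d+1}\alpha\Big\rceil,\qquad
\beta:=\frac1q\min\Big\{\frac{\alpha}{2(3d+2)},\frac1{2k+1}\Big\},$$
and an integer $m\ge\max\{r,2k,(\sigma+2)/\beta\}$. Section 3 is applied with this $m$.

Next we take $\epsilon>0$ so small that Lemma 4.1 below holds and
$$\sum_{i\le2\epsilon N}\binom Nin_0^i\le e^N\quad\text{for all }N.\tag{7}$$
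None of these constants depends on $\gamma$. Finally, $\gamma_0$ is chosen so that all smallness requirements on $\gamma$ are met, and $\gamma\le\gamma_0$ is fixed.

Given $\xi$, define the integer $N$ by $e^{\sigma N}\le\xi<e^{\sigma(N+1)}$. We may assume that $N$ is large in terms of $\gamma$. Let $L$ be the power of $2$ in $[e^{-\beta N},2e^{-\beta N})$, and put $\ell:=L^q$. Then
$$\ell^{-(3d+2)}\le e^{\alpha N/2},\qquad\ell^{-(2k+1)}\le e^N,\qquad\ell^\alpha\le L^{d+1},\qquad L^m\le Ce^{-(\sigma+2)N}.\tag{8}$$

Partition $\mathbb R^d$ into dyadic *cells* of side $L$, and each cell into *subcubes* of side $\ell$. Fix a cell $I$, and define its base point $x_0$ by $I=x_0+L[1,2)^d$. Let $W$ consist of $N$ independent blocks, and let $X_t$ be driven by $W$ from $x_0$. The next lemma is proved in Supplement A.

**Lemma 4.1 (Derivatives of typical compositions).** *If $\epsilon$ and then $\gamma$ are small enough, and $N$ is large, there is an event $\mathcal G$, depending only on $x_0$ and $W$, with $\mathbb P(\mathcal G^c)\le2U(x_0)e^{-N}$, on which*

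1. *at most $\epsilon N$ indices $i\le N$ have $|X_{(i-1)n}|>r_1/2$;*
2. *$\|D^jf_W\|\le e^{-N}$ on $B(x_0,4\sqrt dL)$ for $1\le j\le m+1$.*

*The thresholds do not depend on $x_0$.*

**Averaging by a random polynomial:** Let $\Theta$ be a random element of $\{P\in J_{2k}:P(0)=0\}$ with a fixed smooth, compactly supported density. Put
$$v(z):=z+L^{2k+1}\Theta(z/L),\qquad B:=B(0,3\sqrt dL).$$
The coefficients of $v-\mathrm{id}$ are $O(L)$. So for large $N$, $v$ has an inverse on $B(0,1/2)$ which fixes $0$ and equals $\mathrm{id}+O(L)$ in $C^{m+1}$. Moreover $v(I-x_0)\subset B$ and $v^{-1}(B)\subset B(0,4\sqrt dL)$.

Call $P\in J_m$ *admissible* if $\|P-P(0)\|\le1$ and $\|DP(z)^{-1}\|\le4\Lambda^N$ for all $z\in B$.

**Lemma 4.2.** *Let $P$ be admissible, and let $S_1,\dots,S_k\subset I$ be subcubes at mutual distances at least $\ell$. Put*
$$Z_i(P):=\int_{S_i}g\big(P(v(x-x_0))\big)\,d\pi(x).$$
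*Then*
$$\mathbb P\big(|Z_i(P)|>\ell^{d+1}/2\text{ for all }i\big)\le C_\gamma\,\ell^{-2k(d+1)}e^{-\alpha kN}.$$

*Proof.* By Markov's inequality it suffices to show $\mathbb E\prod_iZ_i(P)^2\le C_\gamma e^{-\alpha kN}$. This moment is the integral of
$$\Gamma(z_1,\dots,z_{2k}):=\mathbb E\prod_{l=1}^{2k}g\big(P(v(z_l))\big)$$
over $x_0+z_{2i-1},\,x_0+z_{2i}\in S_i$, with respect to $\pi^{\otimes2k}$.

The tuples with $|z_{2i-1}-z_{2i}|\le e^{-N}$ for all $i$ contribute at most $C_\gamma e^{-\alpha kN}$, by Proposition 2.5. For every other tuple we show $|\Gamma|\le Ce^{-2kN}$. By symmetry we may assume $|z_1-z_2|>e^{-N}$.

Put $\zeta_l:=z_l/L$, $\zeta_0:=0$ and
$$\omega(\zeta):=\prod_{0\le l\le2k,\ l\ne1}\frac{\langle\zeta-\zeta_l,\ \zeta_1-\zeta_l\rangle}{|\zeta_1-\zeta_l|^2}.$$
This polynomial has degree $2k$, equals $1$ at $\zeta_1$, and vanishes at the other $\zeta_l$. By (8), its coefficients are at most $Ce^N\ell^{-2k}\le Ce^{2N}$.

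Let $\mathrm d_j$ denote differentiation with respect to $\Theta$ in the direction $L^{-2k-1}\omega\,e_j$, where $e_j$ is the $j$-th unit vector. This direction has norm at most $Ce^{3N}$. We have $\mathrm d_jv(z_1)=e_j$, and $\mathrm d_jv(z_l)=0$ for $l\ge2$. Define
$$T_i:=\sum_j\big[DP(v(z_1))^{-1}\big]_{ji}\,\mathrm d_j.$$
Then $T_i\,\phi(P(v(z_1)))=(\partial_i\phi)(P(v(z_1)))$ for smooth $\phi$, and $T_i$ annihilates the other factors in $\Gamma$. By (6),
$$\Gamma=\mathbb E\Big[\Big(\sum_iT_i^2\Big)^k\Big\{g_k\big(P(v(z_1))\big)\prod_{l\ge2}g\big(P(v(z_l))\big)\Big\}\Big].$$

Integrate by parts $2k$ times in $\Theta$. Each resulting term contains $2k$ entries of $(DP)^{-1}$ and $2k$ derivatives. By admissibility, a derivative of order $j$ of such an entry is at most $C\Lambda^{(j+1)N}$. A derivative of order $j$ of the density of $\Theta$ is at most $Ce^{3jN}$. Hence
$$|\Gamma|\le C(\Lambda^{2N}e^{3N})^{2k}\xi^{-2k}\le Ce^{-2kN}.\qquad∎$$

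**Proof of Theorem 2.2.** Call a subcube $S$ *exceptional* if $|\int_Sg\circ f_W\,d\pi|>\ell^{d+1}$. We show that a cell is unlikely to contain more than a bounded number of exceptional subcubes.

*Step 1: Coupling.* Draw $\Theta$ and put $E_0:=j_0(v^{-1}-\mathrm{id})$. For large $N$ we have $\|E_0\|\le CL\le\delta$. Conditionally on $\Theta$, construct $(W,\tilde W,\mathbf c)$ by Proposition 3.3. Then $W$ has the correct law.

Let $\mathcal G'$ be the intersection of $\mathcal G$ with the event in Proposition 3.3(d). Then $\mathbb P(\mathcal G'^c)\le3U(x_0)e^{-N}$. On $\mathcal G'$ at most $2\epsilon N$ labels differ from $\varnothing$. By (7), this leaves at most $e^N$ possible values of $\mathbf c$.

*Step 2: Approximation from a short list.* Work on $\mathcal G'$, and put
$$G(z):=f_W(x_0+v^{-1}(z)),\qquad P:=j_0G=f_W\star(Q_0+E_0).$$
On $B$ we have $\|D^jG\|\le Ce^{-N}$ for $1\le j\le m+1$, and $\|(DG)^{-1}\|\le2\Lambda^N$. Taylor's formula gives $\|G-P\|_{C^1(B)}\le CL^m$.

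By Proposition 3.3(c), $P=u_{Q(0),E_N}\star Q$ with $Q=Q[\tilde W,\mathbf c]$. The local inverse of $u_{Q(0),E_N}$ has bounded derivatives, so
$$\|Q-Q(0)\|\le Ce^{-N}.\tag{9}$$

Truncate $E_N$ at degree $r$, and round its coefficients towards zero to multiples of $e^{-(\sigma+2)N}$. The result $\tilde E$ lies in a deterministic set of at most $e^{(\sigma+3)N\dim J_r}$ elements. Put $\tilde P:=u_{Q(0),\tilde E}\star Q$.

The difference $P-\tilde P$ is the $m$-jet of $(E_N-\tilde E)\circ(Q-Q(0))$. By (9), the discarded terms of degree greater than $r$ contribute at most $Ce^{-rN}$. So $\|P-\tilde P\|\le Ce^{-(\sigma+2)N}$. Together with (8) this yields
$$\|G-\tilde P\|_{C^1(B)}\le Ce^{-(\sigma+2)N}.$$
In particular $\tilde P$ is admissible for large $N$. Since $f_W(x)=G(v(x-x_0))$, (6) and (8) give
$$\big|g(f_W(x))-g\big(\tilde P(v(x-x_0))\big)\big|\le Ce^{-2N}\le\ell^{d+1}/2,\qquad x\in I.\tag{10}$$

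We have shown that, on $\mathcal G'$, (10) holds for some member $\tilde P$ of a list $\mathcal L(\tilde W)$ of admissible polynomials. For each $\tilde w$, the list $\mathcal L(\tilde w)$ is obtained by running through the possible $c$ and $\tilde E$. It does not depend on $\Theta$ and has at most $e^{AN}$ members. The exponent $A$ was fixed before $k$ and $m$.

*Step 3: Few exceptional subcubes.* Fix $S_1,\dots,S_k$ as in Lemma 4.2. If $\mathcal G'$ occurs and all $S_i$ are exceptional, then (10) gives $|Z_i(\tilde P)|>\ell^{d+1}/2$ for all $i$.

The bound in Proposition 3.3(b) holds conditionally on $\Theta$. Summing over $\tilde w$ and over the at most $e^{AN}$ pairs $(c,\tilde E)$ which give an admissible polynomial, Lemma 4.2 yields
$$\mathbb P(\mathcal G',\text{ all }S_i\text{ exceptional})\le\sum_{\tilde w}p(\tilde w)\,e^{AN}\,C_\gamma\ell^{-2k(d+1)}e^{-\alpha kN}.$$

There are at most $\ell^{-dk}$ such $k$-tuples. Any $2^dk$ subcubes of $I$ contain one, as is seen by sorting them according to the parities of their coordinates. By (8) and the choice of $k$,
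$$\mathbb P(\mathcal G',\ I\text{ contains at least }2^dk\text{ exceptional subcubes})\le C_\gamma e^{AN-\alpha kN/2}\le C_\gamma e^{-N}.$$

If there are fewer than $2^dk$, Proposition 2.5 and (8) give
$$\Big|\int_Ig\circ f_W\,d\pi\Big|\le(L/\ell)^d\ell^{d+1}+C_\gamma\ell^\alpha\le C_\gamma L^{d+1}.$$
Since $U(x_0)\le C_\gamma\inf_IU$, we obtain
$$\mathbb E\Big|\int_Ig\circ f_W\,d\pi\Big|\le C_\gamma L^{d+1}+C_\gamma e^{-N}\int_IU\,d\pi.\tag{11}$$

*Step 4: Summation.* By stationarity, $\int g\,d\pi=\mathbb E\int g\circ f_W\,d\pi$. At most $CL^{-d-1/2}$ cells meet $B(0,L^{-1/(2d)})$. By Lemma 2.3, the complement of this ball has measure at most $C_\gamma L^{1/2}$. Summing (11) gives
$$\Big|\int g\,d\pi\Big|\le C_\gamma(L^{1/2}+e^{-N}).$$
This proves (5) with $s:=\beta/(2\sigma)\in(0,1)$.

The expansion $\pi=\pi*\chi+\sum_{j\ge1}\pi*\psi_{2^j}$ holds in the sense of distributions. By (5) it converges in $L^1$, so $\pi$ has a density. By Bernstein's inequality, translation by $y$ changes the $j$-th term by at most $C_\gamma2^{-js}\min\{1,2^j|y|\}$ in $L^1$. The same bound with $j=0$ holds for $\pi*\chi$. Summing over $j$ completes the proof. ∎

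## 5 Application to Elo ratings

We treat the Elo system as a case of online estimation in a generalized linear model. Let $(Z_t,S_t)\in\mathbb R^d\times\mathbb R$ be i.i.d. with finitely many values, and let
$$X_t=X_{t-1}+\gamma\big\{S_t-b(\langle Z_t,X_{t-1}\rangle)\big\}Z_t.\tag{12}$$

**Assumption 5.1.**

- **(E1)** $b$ is real analytic, $b'>0$, and $b$ and all its derivatives are bounded.
- **(E2)** The support $\mathcal Z$ of $Z_t$ consists of nonzero vectors and spans $\mathbb R^d$. The graph on $\mathcal Z$ joining non-orthogonal vectors is connected.
- **(E3)** There is $\rho\in\mathbb R^d$ such that $\mathbb E[S_t\mid Z_t=z]=b(\langle z,\rho\rangle)$ and $\operatorname{Var}(S_t\mid Z_t=z)>0$ for all $z\in\mathcal Z$.

**Theorem 5.2.** *Under Assumption 5.1, the conclusion of Theorem 2.2 holds for (12).*

In the Elo system there are $d+1\ge2$ players with true skills $\rho^i$. Ratings and skills are normalized to have sum zero. A pair $(i,j)$ is drawn at random and produces a score $S$ with mean $b(\rho^i-\rho^j)$. The amount $K\{S-b(x^i-x^j)\}$ is then transferred from the rating $x^j$ to the rating $x^i$.

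**Corollary 5.3 (Density of Elo ratings).** *Let $b(t)=\tanh(ct)$ with $c>0$, or let $b$ be any function satisfying (E1). Suppose that the pairs drawn with positive probability form a connected graph on the players, and that each score is nonconstant and takes finitely many values. Then there is $K_0>0$ such that for every $K\in(0,K_0]$ the stationary distribution of the rating vector is absolutely continuous with respect to Lebesgue measure on the zero-sum subspace.*

*Proof.* This is (12) on the zero-sum subspace, with $\gamma=K$ and $z=e_i-e_j$. These vectors span the subspace because the graph is connected. Vectors of edges with a common vertex are non-orthogonal. So (E2) holds. ∎

For Theorem 5.2 the main task is to verify (A3). We first consider a single direction.

**Lemma 5.4.** *Let $\varphi\in\mathbb R[[t]]$ satisfy $\varphi(0)=0$ and $\varphi'(0)\ne0$, and suppose that its derivatives span an infinite-dimensional space. Let $V_\nu^\circ$ be the bracket spaces generated by $V_1^\circ:=\operatorname{span}\{\partial_t,\varphi\,\partial_t\}$. Then for every $m$ and all sufficiently large $\nu$, every $m$-jet at $0$ is the jet of an element of $V_\nu^\circ$.*

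*Proof.* In the formal coordinate
$$y=t\exp\int_0^t\Big(\frac{\varphi'(0)}{\varphi(t')}-\frac1{t'}\Big)dt'$$
we have $\varphi\,\partial_t=\varphi'(0)\,y\partial_y$. Put $\mathsf e_i:=y^{i+1}\partial_y$ for $i\ge-1$. Then $[\mathsf e_i,\mathsf e_j]=(j-i)\mathsf e_{i+j}$ and $\mathsf e_0\in V_1^\circ$.

Write $\partial_t=\sum_iG_i\mathsf e_i$, where $G_{-1}\neq0$. The fields $\varphi^{(j)}\partial_t\in V_{j+1}^\circ$ span an infinite-dimensional space. So there are $\nu_0$ and $Y=\sum_jY_j\mathsf e_j\in V_{\nu_0}^\circ$ with $Y_l\ne0$ for some $l\ge\max\{m,2\}$.

Take linear combinations of $[(\operatorname{ad}\mathsf e_0)^{\mu'}\partial_t,\ (\operatorname{ad}\mathsf e_0)^{\mu-\mu'}Y]$ over $0\le\mu'\le\mu$. This shows that, for every homogeneous polynomial $H$ of degree $\mu$ in two variables,
$$\sum_{i,j\ge-1,\ i\neq j}H(i,j)\,(j-i)\,G_iY_j\,\mathsf e_{i+j}\in V^\circ_{\mu+\nu_0+1}.\tag{13}$$

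Only finitely many pairs in this sum have $i+j\le l-1$. Since $l\ge2$, none of them except $(-1,l)$ is proportional to $(-1,l)$. For each large $\mu$, a product of linear forms therefore gives an $H$ which vanishes at all the other pairs but not at $(-1,l)$. The field (13) then vanishes at $0$ to order exactly $l$.

A bracket with $\partial_t$ lowers a positive order of vanishing by exactly one. So for all large $\nu$, the space $V_\nu^\circ$ contains fields of each order $0,1,\dots,l$. ∎

**Lemma 5.5.** *Under (E2), the fields $\langle z,x\rangle^jz$ with $z\in\mathcal Z$ and $j\ge0$ generate the Lie algebra of all polynomial vector fields on $\mathbb R^d$.*

*Proof.* Let $\mathfrak h$ be the generated algebra. Identify linear fields with matrices, so that the bracket is the commutator up to sign.

Suppose $\langle z,z'\rangle\ne0$. The commutator of $zz^\top$ and $z'z'^\top$ gives $zz'^\top-z'z^\top\in\mathfrak h$. The commutator of $zz^\top$ with this matrix is
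$$|z|^2(zz'^\top+z'z^\top)-2\langle z,z'\rangle zz^\top.$$
Hence $zz'^\top\in\mathfrak h$. Moreover, the commutator of $zz'^\top$ and $z'z''^\top$ is $|z'|^2zz''^\top-\langle z,z''\rangle z'z'^\top$, so the relation $zz'^\top\in\mathfrak h$ is transitive. By (E2), $\mathfrak h$ contains all linear fields.

The homogeneous fields of degree $j$ in $\mathfrak h$ therefore form a space that is invariant under linear changes of coordinates near the identity. Invariance is an algebraic condition, so it holds for all linear changes of coordinates. The orbit of $\langle z,x\rangle^jz$, together with scalar multiples, contains every $\langle\lambda,x\rangle^jy$ with $\langle\lambda,y\rangle\ne0$. By continuity the space contains these fields for all $\lambda,y$, and they span all homogeneous fields of degree $j$. ∎

**Proof of Theorem 5.2.** Shift the origin to $\rho$, and put $b_z(t):=b(\langle z,\rho\rangle+t)-b(\langle z,\rho\rangle)$. The letters are the values of $(Z_t,S_t)$. Condition (A1) follows from (E1).

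By (E3),
$$\bar F(x)=-\sum_z\mathbb P(Z_t=z)\,b_z(\langle z,x\rangle)\,z.$$
We have $t\,b_z(t)\ge c\min\{|t|,t^2\}$ and $\max_z|\langle z,x\rangle|\ge c|x|$. This gives (A2).

Each $z$ occurs with two different scores. So $V_1$ contains the constant field $z$ and the field $b_z(\langle z,x\rangle)z$.

The derivatives of $b$ span an infinite-dimensional space. Otherwise the integrable function $b'$ would solve a nontrivial linear differential equation with constant coefficients, and its Fourier transform would vanish. By analyticity the same holds for the Taylor series of $b_z$, so Lemma 5.4 applies to it.

The map $\varphi\,\partial_t\mapsto|z|^{-2}\varphi(\langle z,x\rangle)z$ preserves brackets. Hence for any $z,j,m'$ and all large $\nu$, some element of $V_\nu$ has the same $m'$-jet at $0$ as $\langle z,x\rangle^jz$.

Now fix $m$. By Lemma 5.5, $J_m$ is spanned by the jets of finitely many iterated brackets of fields $\langle z,x\rangle^jz$. Let $\mu$ bound the number of entries in these brackets. The $m$-jet of each bracket depends only on the $(m+\mu)$-jets of its entries. For large $\nu$, replace the entries by elements of spaces $V_{\nu_i}$ with the same $(m+\mu)$-jets, where all $\nu_i$ are large and $\sum_i\nu_i=\nu$. The resulting brackets lie in $V_\nu$. This proves (A3), and Theorem 2.2 applies. ∎

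## 6 Concluding Remarks

We have shown that a bracket condition on jets forces the stationary distribution of a stable recursion with discrete innovations to be absolutely continuous for all small step sizes. The small step size makes rearrangements of the innovations plentiful. The bracket condition lets these rearrangements absorb polynomial perturbations of high degree.

For Elo ratings this settles the existence of a density when $K$ is small. The threshold $K_0$ depends on the model, including the number of players, and we have not made it explicit. We do not decide what happens for larger $K$. The simulations of Cortez and Tossounian (2024) also suggest that the density is smooth for small $K$. We prove only the fractional regularity in $L^1$ stated in Theorem 2.2.

## 7 Supplement A

We prove here the auxiliary estimates of Sections 2 and 4.

### 7.1 Proofs of Section 2

**Proof of Lemma 2.3.** The function $\phi(x):=\sqrt{1+|x|^2}$ has bounded Hessian and satisfies $|\nabla\phi|^2\le h$. By (A2), $\langle\nabla\phi,\bar F\rangle\le-\kappa h/\sqrt2$. Taylor's formula and Hoeffding's lemma give, for small fixed $\theta$,
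$$\frac{\mathbb E\,U(f_{\varepsilon_1}(x))}{U(x)}\le\exp\big(-\theta\kappa h(x)/\sqrt2+C\theta^2h(x)+C\gamma\big)\le e^{-ch(x)+C\gamma}.$$
Since $U\ge1$, iteration gives $\mathbb E_x\exp(c\sum_{t<T}h(X_t))\le U(x)e^{C\gamma T}$. Markov's inequality with $R^2:=(C+1)/c$ proves the tail bound.

For small $\gamma$ the same display gives $\mathbb E_xU(X_1)\le e^{-c/2}U(x)+C_\gamma$. Thus, for every $T>0$,
$$\int\min\{U,T\}\,d\pi\le\int\min\{e^{-ct/2}U+C_\gamma,\ T\}\,d\pi.$$
Let $t\to\infty$ and then $T\to\infty$. ∎

**Proof of Lemma 2.4.** For any fixed $\tau$, part 1 follows from (A1), the chain rule and the discrete Gronwall inequality.

For fixed $x$, the pair $(X_t,\partial_xX_t)$ follows the Euler scheme for $\dot x=\bar F(x)$ and its variational equation. The deviation from this scheme over $n$ steps is a martingale of size $O(\sqrt\gamma)$ in $L^2$. By Gronwall's inequality, $Df_W(x)$ converges in probability to the derivative of the time-$\tau$ flow of $\bar F$. By part 1, the convergence is uniform on compact sets.

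By (A2), $\bar F(0)=0$, and $H:=D\bar F(0)$ satisfies $\|e^{\tau H}\|\le e^{-\kappa\tau}$. So there is $r_0=r_0(\tau)$ with
$$\mathbb P\big(\|Df_W\|\le e^{-\kappa\tau/2}\text{ on }B(0,r_0)\big)\to1.\tag{14}$$
This proves part 2 if $\tau\ge4/\kappa$.

For part 3, start from $X_0=0$. By (A2), $\mathbb E|X_t|^2\le Ct\gamma^2=O(\gamma)$ for $t\le n$. Compare $X_t$ with
$$X_t'=(1+\gamma H)X_{t-1}'+\gamma F_{\varepsilon_t}(0),\qquad X_0'=0.$$
The error in each step consists of a drift $O(\gamma|X_{t-1}|^2)$ and a martingale difference $O(\gamma|X_{t-1}|)$. Hence $\mathbb E|X_n-X_n'|=O(\gamma)$. By Lindeberg's theorem,
$$\gamma^{-1/2}f_W(0)\overset d\to N(0,\Sigma_\tau),\qquad\Sigma_\tau:=\int_0^\tau e^{tH}\Big(\sum_ap_aF_a(0)F_a(0)^\top\Big)e^{tH^\top}dt.$$

Some $F_a(0)$ is nonzero, since otherwise all brackets would vanish at $0$, contrary to (A3). Thus $\Sigma_\tau\succeq\Sigma_1\ne0$ for $\tau\ge1$.

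On the event in (14), $|f_W^{-1}(y)|\le3R\sqrt\gamma$ implies $|f_W(0)-y|\le3R\sqrt\gamma\,e^{-\kappa\tau/2}$. Project onto a direction in which $\Sigma_1$ is nondegenerate. This gives
$$\limsup_{\gamma\to0}\ \sup_y\ \mathbb P\big(|f_W^{-1}(y)|\le3R\sqrt\gamma\big)\le Ce^{-\kappa\tau/2},$$
with $C$ independent of $\tau$. Choose $\tau$ large. ∎

**Proof of Proposition 2.5.** Let $(X_t)_{t\le0}$ be the stationary chain, and fix $N\ge1$. By Lemma 2.3, outside an event of probability $C_\gamma e^{-N}$ we have
$$\sum_{t_0=0}^{n-1}\sum_{i=1}^Nh(X_{-t_0-in})<R^2\gamma nN.$$
Then there is a $t_0$ for which at least $N/2$ indices $i$ satisfy $|X_{-t_0-in}|\le2R\sqrt\gamma$.

For fixed $t_0$, let $y_i$ be the preimage of $y$ under the composition of the last $t_0+in$ maps. Suppose $|X_0-y|\le R\sqrt\gamma\,\Lambda^{-N-1}$. Then $|y_i-X_{-t_0-in}|\le R\sqrt\gamma$ for all $i\le N$. So, for the $t_0$ found above, at least $N/2$ indices satisfy $|y_i|\le3R\sqrt\gamma$.

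For each fixed $t_0$, the point $y_i$ is the preimage of $y_{i-1}$ under a block independent of $y_0,\dots,y_{i-1}$. By Lemma 2.4(3), the last event has probability at most $2^N16^{-N/2}=2^{-N}$. Summing over $t_0$ gives
$$\pi\big(B(y,R\sqrt\gamma\,\Lambda^{-N-1})\big)\le n2^{-N}+C_\gamma e^{-N}.$$
Since $N$ is arbitrary, the assertion follows. ∎

### 7.2 Proofs of Section 4

**Proof of Lemma 4.1.** Put $r_2:=\min\{r_0,r_1\}/2$. Let $\mathcal G$ be the event that at most $\epsilon N$ blocks are not contracting and at most $\epsilon N$ blocks start at a point with $|X_{(i-1)n}|>r_2$. Part 1 holds on $\mathcal G$.

By Lemma 2.4(2), the first requirement fails with probability at most $e^{-N}$ when $\gamma$ is small. If $|X_{(i-1)n}|>r_2$, then $h(X_t)\ge r_2^2/4$ during at least $cn$ steps of block $i$, because the steps are $O(\gamma)$. So failure of the second requirement implies
$$\sum_{t<nN}h(X_t)\ge c\epsilon r_2^2nN/4\ge R^2\gamma nN$$
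for small $\gamma$. By Lemma 2.3 this has probability at most $U(x_0)e^{-N}$.

Now work on $\mathcal G$. Let $\Phi_i:=f_{W_1\dots W_i}$, restricted to $B(x_0,4\sqrt dL)$. Call a block good if it is contracting and starts within distance $r_2$ of $0$. At most $2\epsilon N$ blocks are not good.

Take $2\epsilon\log\Lambda<\beta$. By induction on $i$, for large $N$ the image of $\Phi_i$ has diameter at most $8\sqrt dL\Lambda^{2\epsilon N}<r_0/2$. Each good block therefore has derivative at most $e^{-2}$ on the whole incoming image. Along these trajectories, any $i'$ consecutive blocks have derivative at most $\Gamma_0e^{-2i'}$, where $\Gamma_0:=(e^2\Lambda)^{2\epsilon N}$.

We claim that $\|D^j\Phi_i\|\le M_je^{-2i}$, with $M_1:=\Gamma_0$ and $M_j:=C\Gamma_0M_{j-1}^j$. For $j\ge2$, Faà di Bruno's formula gives
$$D^j\Phi_i=Df_{W_i}(\Phi_{i-1})\,D^j\Phi_{i-1}+\mathcal R_i.$$
Each term of $\mathcal R_i$ contains between $2$ and $j$ derivatives of $\Phi_{i-1}$, all of order less than $j$. So $\|\mathcal R_i\|\le CM_{j-1}^je^{-4i}$. Since $D^j\Phi_0=0$,
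$$\|D^j\Phi_i\|\le\sum_{i'\le i}\Gamma_0e^{-2(i-i')}\,CM_{j-1}^je^{-4i'}\le M_je^{-2i}.$$
Thus $M_{m+1}\le C\Gamma_0^{C}$, with $C$ independent of $\epsilon$ and $N$. For small $\epsilon$ and large $N$ this is at most $e^N$, which proves part 2. ∎

## References

- Aldous, D. (2017). Elo ratings and the sports model: a neglected topic in applied probability? *Statist. Sci.* 32.
- Algom, A., Rodriguez Hertz, F. and Wang, Z. (2026). Absolutely continuous convolutions and projections of fractal measures. arXiv:2609.36035.
- Bellare, M. and Rompel, J. (1994). Randomness-efficient oblivious sampling. *Proc. 35th FOCS.*
- Bourgain, J. and Guth, L. (2011). Bounds on oscillatory integral operators based on multilinear estimates. *Geom. Funct. Anal.* 21.
- Brown, A., Lee, H., Obata, D. and Ruan, Y. (2024). Absolute continuity of stationary measures. arXiv:2409.18252.
- Brown, A., Lee, H., Obata, D. and Ruan, Y. (2025). Absolute continuity of stationary measures for random surface dynamics. arXiv:2510.26194.
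- Cortez, R. and Tossounian, H. (2024). Convergence and stationary distribution of Elo rating systems. arXiv:2410.09180.
- Dieuleveut, A., Durmus, A. and Bach, F. (2020). Bridging the gap between constant step size stochastic gradient descent and Markov chains. *Ann. Statist.* 48.
- Erdős, P. (1939). On a family of symmetric Bernoulli convolutions. *Amer. J. Math.* 61.
- Hairer, M. (2002). Exponential mixing properties of stochastic PDEs through asymptotic coupling. *Probab. Theory Related Fields* 124.
- Kittle, S. (2023). Absolutely continuous Furstenberg measures. arXiv:2305.05757.
- Kittle, S. and Kogler, C. (2024). On absolute continuity of inhomogeneous and contracting on average self-similar measures. arXiv:2409.18936.
- Neumann, B. H. and Taylor, T. (1963). Subsemigroups of nilpotent groups. *Proc. Roy. Soc. Ser. A* 274.
- Olesker-Taylor, S. and Zanetti, L. (2024). An analysis of Elo rating systems via Markov chains. arXiv:2406.05869.
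- Shirokoff, D. and Zaleski, P. (2024). Convergence of Markov chains for constant step-size stochastic gradient descent with separable functions. arXiv:2409.12243.
- Simon, K., Solomyak, B. and Urbański, M. (2001). Invariant measures for parabolic IFS with overlaps and random continued fractions. *Trans. Amer. Math. Soc.* 353.
- Solomyak, B. (1995). On the random series $\sum\pm\lambda^n$ (an Erdős problem). *Ann. of Math.* 142.
- Varjú, P. (2019). Absolute continuity of Bernoulli convolutions for algebraic parameters. *J. Amer. Math. Soc.* 32.
- *Absolute continuity of measures generated by parametrized holomorphic IFS* (2026). arXiv:2612.33104.
- *Absolute continuity and sharp integrability thresholds for algebraic Bernoulli convolutions outside the Salem case* (2026). arXiv:2612.39357.
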